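\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\CP{{\mathbb{CP}}}
\def\cR{{\mathcal R}}
\def\g{{\mathfrak g}}
\def\e{{\varepsilon}}
\def\bdot{{\bullet}}
\def\SO{{\mathrm{SO}}}
\def\vol{{\mathrm{vol}}}

\newcommand\diam{\operatorname{diam}}
\newcommand\Ric{\operatorname{Ric}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Obstructions to Almost Nonnegative Curvature Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}


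\maketitle

\section{Introduction}

A closed connected manifold $M$ has {\em almost nonnegative curvature operator} if, for every $\e>0$, it carries a Riemannian metric whose curvature operator $\cR : \Lambda^2 TM \to \Lambda^2 TM$ satisfies
\begin{equation}
\label{eqn:anco}
\diam(M)^2\,\cR \ge -\e.
\end{equation}
Replacing $\cR$ by the sectional curvature gives the a priori weaker notion of {\em almost nonnegative sectional curvature}.

Manifolds with $\cR\ge 0$ have been classified, the last step being due to B\"ohm and Wilking \cite{bohm-wilking}. Many more manifolds satisfy the approximate condition. All nilmanifolds do, and Herrmann, Sebastian and Tuschmann \cite{hst} found simply connected examples that have no metric with $\cR\ge 0$. They asked \cite[Question~4.2]{hst} whether there is a closed manifold of almost nonnegative sectional curvature that does not have almost nonnegative curvature operator. In this paper we show that there is one in every dimension $\ge 4$. In lower dimensions the two conditions coincide.

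The difficulty is collapse. Bamler, Cabezas-Rivas and Wilking \cite{bcw} used the Ricci flow to prove that if the metrics in (\ref{eqn:anco}), scaled to have diameter 1, have volume bounded away from zero, then $M$ has a metric with $\cR\ge 0$. Lott \cite{lott} gave a local model for the collapsed case under a smoothing assumption. Without extra hypotheses, the main tool is the quantitative Bochner technique of Li \cite{li}, Gallot \cite{gallot} and B\'erard \cite{berard}. It shows that the real Betti numbers of an $n$-manifold satisfying (\ref{eqn:anco}) with $\e$ small obey
\begin{equation}
\label{eqn:berard}
b_p(M) \le \binom{n}{p}.
\end{equation}
No manifold of almost nonnegative sectional curvature is known to violate these inequalities. Our first result is an obstruction of a different kind. Denote the $k$-torus by $T^k$, and the indices of inertia of the intersection form of an oriented 4-manifold by $b^+$ and $b^-$.

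\begin{bigtheorem}
\label{thm:main}
For each $n\ge 4$ there is an $\e>0$ with the following property. If $X$ is a closed connected oriented 4-manifold with $b_1(X)=0$, and if $X\times T^{n-4}$ has a metric satisfying (\ref{eqn:anco}), then
$$
b^+(X),\ b^-(X) \in \{0,1,3\}.
$$
\end{bigtheorem}

The metric need not be a product. No upper bound on its curvature and no lower bound on its volume is assumed. Cheeger \cite{cheeger} constructed a metric of nonnegative sectional curvature on $\CP^2\#\CP^2$, which has $b^+=2$. This answers the question.

\begin{bigcorollary}
\label{cor:main}
For every $n\ge 4$, the manifold $(\CP^2\#\CP^2)\times T^{n-4}$ has a metric of nonnegative sectional curvature, but does not have almost nonnegative curvature operator.
\end{bigcorollary}

The same method describes the manifolds for which (\ref{eqn:berard}) is close to being sharp. Set $b(M)=\sum_p b_p(M)$. Gromov \cite{gromov} suggested that the torus should maximize $b(M)$ in nonnegative curvature, and (\ref{eqn:berard}) gives $b(M)\le 2^n$ in our setting. Equality forces $b_1=n$, which characterizes the torus by work of Yamaguchi \cite{yamaguchi} and Colding \cite{colding}. It turns out that rigidity persists through the upper half of the possible range.

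\begin{bigtheorem}
\label{thm:gap}
For each $n\ge 3$ there is an $\e>0$ such that the following hold for every closed connected Riemannian $n$-manifold $M$ satisfying (\ref{eqn:anco}).
\begin{enumerate}
\item If $b(M) > 2^{n-1}$, then $M$ is homeomorphic to a nilmanifold.
\item If $b(M) > 3\cdot 2^{n-2}$, then $M$ is homeomorphic to $T^n$.
\item If $M$ is orientable and $b_p(M)=\binom{n}{p}$ for some $0<p<n$, where $p$ and $n$ are not both even, then $M$ is homeomorphic to $T^n$.
\end{enumerate}
\end{bigtheorem}

The constants in (1) and (2) are optimal. The first is attained by $S^2\times T^{n-2}$, and the second by the product of $T^{n-3}$ with a 3-dimensional Heisenberg manifold.

When $\cR \ge 0$, harmonic forms are parallel, so the cohomology ring is the ring of forms fixed by the holonomy group. Both theorems rest on a version of this fact that survives collapse. Set $V=\R^n$. Here and below, $L^2$ norms are taken with respect to the Riemannian measure normalized to have total mass 1.

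\begin{bigtheorem}
\label{thm:limit}
Suppose that $M_i$ is a sequence of closed connected oriented Riemannian $n$-manifolds of diameter 1 with $\cR \ge -\e_i$, where $\e_i\to 0$. After passing to a subsequence, there are a closed subgroup $H$ of $\SO(n)$, subcomplexes $E_i$ of the de~Rham complexes $\Omega^\bdot(M_i)$ whose inclusions are quasi-isomorphisms, and graded isometric isomorphisms
$$
\iota_i : (\Lambda^\bdot V)^H \to E_i
$$
such that, for all $a,b\in (\Lambda^\bdot V)^H$, the forms $\iota_i a$ are uniformly bounded and
$$
\|\nabla \iota_i a\|_2 \to 0, \qquad \|\iota_i a\wedge \iota_i b - \iota_i(a\wedge b)\|_2 \to 0.
$$
\end{bigtheorem}

We call $H$ a {\em limit group} of the sequence. The numbers $0$, $1$ and $3$ in Theorem~\ref{thm:main} are the possible dimensions of the fixed space of a subgroup of $\SO(3)$. The differential of $E_i$ tends to zero but need not vanish, as almost flat nilmanifolds show. So the limit group does not determine the cohomology, and each application needs a way to control cancellation in $E_i$. For Theorem~\ref{thm:main} we use a $K$-theory class attached to the family of twisted de~Rham complexes (Section~\ref{sec:twisted}). For Theorem~\ref{thm:gap} we correct $E_i$ to a model of $M_i$ in the sense of Sullivan \cite{sullivan} (Section~\ref{sec:large}).

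Several of the ingredients have a history. Almost parallel sections arising from small eigenvalues were studied, under two-sided curvature bounds, by Petersen and Sprouse \cite{petersen-sprouse} and by Aubry, Colbois, Ghanaat and Ruh \cite{acgr}, who used them to characterize nilmanifolds. The idea of correcting an approximate solution of the Maurer--Cartan equation is found in the work of Ruh \cite{ruh} and Ghanaat \cite{ghanaat}; our version follows Kuranishi's method. Twisting by closed 1-forms was applied to the condition (\ref{eqn:anco}) by Huang and Tan \cite{huang-tan}.

The examples in Corollary~\ref{cor:main} are simply connected only when $n=4$. This and some other remaining questions are discussed in Section~\ref{sec:problems}.

\section{Estimates from the Bochner Technique}
\label{sec:bochner}

The estimates in this section are standard, or are easy variants of standard ones. Let $M$ be a closed connected Riemannian $n$-manifold. Set $D=d+d^\ast$. The Hodge Laplacian satisfies the Weitzenb\"ock formula
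$$
\Delta = D^2 = \nabla^\ast\nabla + W,
$$
where $W$ is a symmetric endomorphism of $\Lambda^\bdot T^\ast M$ that equals $\Ric$ on 1-forms. If $\cR\ge -\e$, then $W\ge -p(n-p)\e$ on $p$-forms \cite{gallot-meyer}. This is the only way in which the curvature operator enters. So, after renaming $\e$, we assume from now on that
\begin{equation}
\label{eqn:standing}\tag{$\ast$}
\diam M = 1 \quad\text{and}\quad W\ge -\e, \quad\text{where } 0\le\e\le 1.
\end{equation}
In this section $C$ denotes a constant that depends only on $n$.

For every form $\alpha$ we have
\begin{equation}
\label{eqn:D-nabla}
|D\alpha|^2 \le n|\nabla\alpha|^2 \quad\text{and}\quad \|\nabla\alpha\|_2^2 \le \|D\alpha\|_2^2 + \e\|\alpha\|_2^2.
\end{equation}
Since $\Ric\ge -1$ and $\diam M=1$, the eigenvalue and heat kernel estimates of Li and Yau \cite{li-yau:eigen,li-yau:heat} show that every smooth function $f$, with mean value $\bar f$, satisfies
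\begin{equation}
\label{eqn:li-yau}
\|f-\bar f\|_2 \le C\|df\|_2 \quad\text{and}\quad \|e^{-\Delta}f\|_\infty \le C\|f\|_1.
\end{equation}
The volume does not appear because the measure is normalized.

\begin{lemma}
\label{lem:heat}
If $\alpha$ is a smooth form and $0<t\le 2$, then
$$
\|e^{-\Delta}\alpha\|_\infty \le C\|\alpha\|_2 \quad\text{and}\quad \|De^{-t\Delta}\alpha\|_\infty \le Ct^{-1/2}\|\alpha\|_\infty.
$$
\end{lemma}

\begin{proof}
Set $\alpha_t=e^{-t\Delta}\alpha$. The Weitzenb\"ock formula gives
\begin{equation}
\label{eqn:subsolution}
(\partial_t+\Delta)|\alpha_t|^2 \le -2|\nabla\alpha_t|^2+2\e|\alpha_t|^2.
\end{equation}
By the maximum principle, $|\alpha_1|^2\le e^{2\e}e^{-\Delta}|\alpha|^2$. The first inequality now follows from (\ref{eqn:li-yau}).

The form $D\alpha_t$ also solves the heat equation, so it too satisfies (\ref{eqn:subsolution}). Set $u=t|D\alpha_t|^2+\frac n2|\alpha_t|^2$. By (\ref{eqn:D-nabla}),
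$$
(\partial_t+\Delta)u \le |D\alpha_t|^2-n|\nabla\alpha_t|^2+2\e u\le 2\e u.
$$
Hence $u\le \frac n2 e^{2\e t}\|\alpha\|_\infty^2$, which gives the second inequality.
\end{proof}

\begin{corollary}[cf.\ \cite{li}]
\label{cor:li}
Let $L$ be the span of the eigenforms of $\Delta$ with eigenvalue at most 1. Then $\|\alpha\|_\infty\le C\|\alpha\|_2$ for all $\alpha\in L$, and $\dim L$ is bounded in terms of $n$.
\end{corollary}

\begin{proof}
Each $\alpha\in L$ equals $e^{-\Delta}\beta$ for some $\beta$ with $\|\beta\|_2\le e\|\alpha\|_2$. This gives the first assertion. Evaluation at a point $x$ is thus a map of norm at most $C$ from $L$ to a space of dimension $2^n$. So an orthonormal basis $\{e_a\}$ of $L$ satisfies $\sum_a|e_a(x)|^2\le 2^nC^2$. Now integrate over $M$.
\end{proof}

\begin{remark}
Since only (\ref{eqn:standing}) is used, the theorems hold under weaker hypotheses than (\ref{eqn:anco}). By Petersen and Wink \cite{petersen-wink}, it is enough to impose the lower bound on the sum of the lowest $\lceil n/2\rceil$ eigenvalues of $\cR$.
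\end{remark}

\section{The Limit Group}
\label{sec:limit}

In this section we prove Theorem~\ref{thm:limit}. Let $M_i$ be a sequence of oriented $n$-manifolds satisfying (\ref{eqn:standing}) with $\e=\e_i\to 0$. We pass to subsequences freely. From here on, constants may depend on the sequence, but not on $i$.

\subsection{Small eigenvalues}

By Corollary~\ref{cor:li}, we may assume that in each degree the number of eigenvalues of $\Delta$ in $[0,1]$ is independent of $i$, and that each of these eigenvalues converges. There are then numbers $\delta_i\to0$ and $\gamma>0$, with $0\le\delta_i<\gamma<1$, such that the spectrum of $\Delta$ on $\Omega^\bdot(M_i)$ lies in
$$
[0,\delta_i^2]\cup[\gamma^2,\infty).
$$
Define $E_i$ to be the span of the eigenforms with eigenvalue in $[0,\delta_i^2]$. It is a graded subcomplex that contains the harmonic forms, and its dimension $N$ is independent of $i$. Every $\alpha\in E_i$ satisfies
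\begin{equation}
\label{eqn:low}
\|\alpha\|_\infty\le C\|\alpha\|_2,\quad \|d\alpha\|_2\le\delta_i\|\alpha\|_2,\quad \|\nabla\alpha\|_2^2\le(\delta_i^2+\e_i)\|\alpha\|_2^2.
\end{equation}

Denote orthogonal projection onto $E_i$ by $P$. It commutes with $d$. The spectral gap and (\ref{eqn:D-nabla}) give a converse to the last inequality: every smooth form $\alpha$ satisfies
\begin{equation}
\label{eqn:converse}
\|\alpha-P\alpha\|_2\le\gamma^{-1}\|D\alpha\|_2\le C\|\nabla\alpha\|_2.
\end{equation}
Set $h=d^\ast\Delta^{-1}(1-P)$. Then
\begin{equation}
\label{eqn:contraction}
dh+hd=1-P \quad\text{and}\quad hP=Ph=h^2=0.
\end{equation}
In particular, $P$ and the inclusion of $E_i$ are quasi-isomorphisms.

\begin{lemma}
\label{lem:h}
Every smooth form $\alpha$ on $M_i$ satisfies $\|h\alpha\|_2\le C\|\alpha\|_2$ and $\|h\alpha\|_\infty\le C\|\alpha\|_\infty$.
\end{lemma}

\begin{proof}
The first inequality holds with $C=\gamma^{-1}$. For the second, we may assume that $\alpha$ is homogeneous. Set $\beta=(1-P)\alpha$. Then $\|\beta\|_\infty\le C\|\alpha\|_\infty$ by (\ref{eqn:low}), and
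$$
h\alpha=\int_0^\infty d^\ast e^{-t\Delta}\beta\,dt.
$$
The integrand is bounded pointwise by $|De^{-t\Delta}\beta|$. For $t\le 2$, this is at most $Ct^{-1/2}\|\beta\|_\infty$ by Lemma~\ref{lem:heat}. For $t\ge2$, the two parts of that lemma give
$$
\|De^{-t\Delta}\beta\|_\infty\le C\|e^{-(t-2)\Delta}\beta\|_2\le Ce^{-\gamma^2(t-2)}\|\beta\|_2.
$$
Both bounds are integrable.
\end{proof}

\subsection{Covariants}

Write $\Lambda$ for $\Lambda^\bdot V$. By a {\em covariant} we mean an $\SO(n)$-equivariant polynomial map $F:\Lambda^{\oplus N}\to\Lambda$. By Hilbert's finiteness theorem, the covariants form a finitely generated module over the ring of invariant polynomials on $\Lambda^{\oplus N}$. We also need the following well known fact.

\begin{lemma}
\label{lem:covariants}
If $e\in\Lambda^{\oplus N}$ has stabilizer $H$ in $\SO(n)$, then the set of values $F(e)$ of all covariants is $\Lambda^H$.
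\end{lemma}

\begin{proof}
The values form a linear subspace of $\Lambda^H$. If $a\in\Lambda^H$, then $ge\mapsto ga$ is a continuous equivariant map from the compact orbit of $e$ to $\Lambda$. Approximate it uniformly by polynomial maps and average these over $\SO(n)$. This shows that $a$ is a limit of values. Since a linear subspace of $\Lambda$ is closed, $a$ is a value.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

Choose an orthonormal basis $e_i=(e_{i,1},\dots,e_{i,N})$ of $E_i$ that consists of homogeneous forms whose degrees are independent of $i$. Take its last member to be the volume form $\vol_i$. Let $\mathcal F$ be a finite set of covariants that generates the module of all covariants and contains the maps $(x_1,\dots,x_N)\mapsto x_a\wedge x_b$.

Each $F\in\mathcal F$ can be evaluated on $e_i$ in any oriented orthonormal frame, and this defines a smooth form $F(e_i)$ on $M_i$. Since the $e_{i,a}$ are uniformly bounded, so is $F(e_i)$, and
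$$
|\nabla F(e_i)|\le C\sum_a|\nabla e_{i,a}|.
$$
By (\ref{eqn:low}) and (\ref{eqn:converse}), $\|F(e_i)-PF(e_i)\|_2\to0$. The coefficients of $PF(e_i)$ in the basis $e_i$ are bounded, so we may assume that they converge. Thus there are real numbers $c_{F,a}$ such that
\begin{equation}
\label{eqn:closed}
\Big\|F(e_i)-\sum_a c_{F,a}\,e_{i,a}\Big\|_2\to0 \quad\text{for all } F\in\mathcal F.
\end{equation}
The pointwise inner product $\langle e_{i,a},e_{i,b}\rangle$ has mean value $\delta_{ab}$ (the Kronecker symbol), and its differential tends to 0 in $L^2$. So (\ref{eqn:li-yau}) gives
\begin{equation}
\label{eqn:orthonormal}
\|\langle e_{i,a},e_{i,b}\rangle-\delta_{ab}\|_2\to0.
\end{equation}

Add up the pointwise squared norms of the finitely many expressions in (\ref{eqn:closed}) and (\ref{eqn:orthonormal}), and choose $x_i\in M_i$ where this sum is at most its mean value. Identify $T^\ast_{x_i}M_i$ with $V$ by an oriented orthonormal frame. We may assume that $e_i(x_i)$ converges to some $e=(e_1,\dots,e_N)\in\Lambda^{\oplus N}$. Then the $e_a$ are homogeneous and orthonormal, and
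\begin{equation}
\label{eqn:closed-limit}
F(e)=\sum_a c_{F,a}\,e_a\quad\text{for all }F\in\mathcal F.
\end{equation}

Let $H$ be the stabilizer of $e$, and let $A$ be the span of the $e_a$. Clearly $A\subseteq\Lambda^H$. By (\ref{eqn:closed-limit}) and the choice of $\mathcal F$, the value at $e$ of every covariant lies in $A$. So $A=\Lambda^H$ by Lemma~\ref{lem:covariants}. Define $\iota_i$ by $\iota_i(e_a)=e_{i,a}$. The assertions about $\iota_i a$ and $\nabla\iota_ia$ follow from (\ref{eqn:low}). The assertion about products follows from (\ref{eqn:closed}) and (\ref{eqn:closed-limit}) applied to $x_a\wedge x_b$. \qed

\medskip

Note that $\iota_i$ takes the unit volume element of $V$ to $\vol_i$. Since the forms $\iota_ia$ are uniformly bounded, induction on $m$ shows that
\begin{equation}
\label{eqn:products}
\|\iota_ia_1\wedge\dots\wedge\iota_ia_m-\iota_i(a_1\wedge\dots\wedge a_m)\|_2\to0
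\end{equation}
for all $a_1,\dots,a_m\in A$. We keep the notation $A=\Lambda^H$ in what follows.

\section{Twisted de Rham Complexes}
\label{sec:twisted}

Suppose now that $M_i$ is diffeomorphic to $X_i\times T^k$, where $k=n-4$ and $X_i$ is a closed connected oriented 4-manifold with $b_1(X_i)=0$. Choose an orthonormal basis $\theta_{i,1},\dots,\theta_{i,k}$ of the harmonic 1-forms on $M_i$. We may assume that $\iota_i^{-1}\theta_{i,j}$ converges to some $\theta_j\in A^1$. The vectors $\theta_j$ are orthonormal and are fixed by $H$. Denote their span by $\Theta$. Then $H$ acts on the 4-dimensional space $\Theta^\perp$ through $\SO(4)$, and
\begin{equation}
\label{eqn:splitting}
A=\Lambda^\bdot\Theta\otimes B,\quad\text{where } B=(\Lambda^\bdot\Theta^\perp)^H.
\end{equation}
The purpose of this section is to compute the Euler characteristic of the graded vector space $B$.

\begin{proposition}
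\label{prop:euler}
For all large $i$, we have $\chi(B)=\chi(X_i)$.
\end{proposition}

When $k=0$ this is immediate, as $B=A\cong E_i$. For the rest of the section we assume that $k>0$. The Euler characteristic of $E_i$ then vanishes, and a finer invariant is needed.

\subsection{Families of complexes}

Let $\B$ be a closed ball about the origin of $\C^k$. Suppose that $K$ is a finite dimensional graded hermitian vector space, and that $\partial_z$, $z\in\B$, is a continuous family of differentials on $K$ which is exact for $z\in\partial\B$. The maps
$$
\partial_z+\partial_z^\ast:K^{\mathrm{even}}\to K^{\mathrm{odd}}
$$
are invertible on $\partial\B$, so they define a class $[K,\partial]$ in $K^0(\B,\partial\B)\cong\Z$. We use the following standard properties \cite[\S\S2.6--2.7]{atiyah}.
\begin{enumerate}
\item[(a)] A family of differentials that is sufficiently close to $\partial$, uniformly on $\B$, is also exact on $\partial\B$ and has the same class.
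\item[(b)] The class is additive in short exact sequences and vanishes for a family that is exact on all of $\B$. By taking mapping cones, one sees that two families joined by a continuous family of quasi-isomorphisms have the same class.
\item[(c)] The class $\beta$ of the Koszul complex $(\Lambda^\bdot\C^k,z\wedge\,\cdot\,)$ generates $K^0(\B,\partial\B)$. Its tensor product with a graded vector space $G$ has class $\chi(G)\beta$.
\end{enumerate}

\subsection{Reduction to the small eigenvalues}

In this subsection and the next, forms have complex coefficients. For $z\in\C^k$, set $\theta_i(z)=\sum_jz_j\theta_{i,j}$, and let $t_z$ be left multiplication by $\theta_i(z)$. Since this form is closed, $d+t_z$ is a differential on $\Omega^\bdot(M_i)$. By (\ref{eqn:low}), $\|\theta_i(z)\|_\infty\le C|z|$.

\begin{lemma}
\label{lem:acyclic}
There is an $r>0$, independent of $i$, such that the complex $(\Omega^\bdot(M_i),d+t_z)$ is exact whenever $0<|z|\le r$.
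\end{lemma}

\begin{proof}
This complex computes the cohomology of a rank one local system. Since $b_1(X_i)=0$, the local system is pulled back from $T^k$. By the K\"unneth formula, its cohomology vanishes unless it is trivial, that is, unless all periods of $\theta_i(z)$ lie in $2\pi\sqrt{-1}\,\Z$. In that case the harmonic form $\theta_i(z)/2\pi\sqrt{-1}$ is real, and is the differential of a map $f:M_i\to\R/\Z$ with $|df|\le C|z|$. As $M_i$ has diameter 1, $f$ is not surjective when $C|z|<1/2$. The harmonic form $\theta_i(z)$ is then exact, so $z=0$.
\end{proof}

By Lemma~\ref{lem:h}, we can shrink $r$, independently of $i$, so that $ht_z$ and $t_zh$ have norm at most $1/2$ on $L^2$ when $|z|\le r$. Let $\B$ be the ball of radius $r$. For $z\in\B$, the operators $1+ht_z$ and $1+t_zh$ are invertible on $L^2$. Since $h$ gains one derivative, they are also invertible on smooth forms. The homological perturbation lemma \cite{crainic}, applied to (\ref{eqn:contraction}), now says that
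$$
\partial_{i,z}=d+Pt_z(1+ht_z)^{-1}
$$
is a differential on $E_i$, and that
\begin{equation}
\label{eqn:projection}
P(1+t_zh)^{-1}:(\Omega^\bdot(M_i),d+t_z)\to(E_i,\partial_{i,z})
\end{equation}
is a quasi-isomorphism. Both operators depend continuously on $z$ in the $L^2$ operator norm. By Lemma~\ref{lem:acyclic}, the class $[E_i,\partial_i]$ is defined.

\subsection{Proof of Proposition~\ref{prop:euler}}

We compute $[E_i,\partial_i]$ in two ways.

The first is topological. Write $\theta_i(z)=\tau(z)+df_z$, where $\tau(z)$ is the pullback of a translation invariant 1-form on $T^k$, and both $\tau(z)$ and the function $f_z$ are linear in $z$. Choose a graded space $G$ of closed forms on $X_i$ that maps isomorphically onto $H^\bdot(X_i;\C)$. Let $K\subset\Omega^\bdot(M_i)$ be the tensor product of the translation invariant forms on $T^k$ with $G$. With the differential $\tau(z)\wedge\,\cdot\,$, it is the Koszul complex tensored with $G$. For $\alpha\in K$ we have
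$$
(d+t_z)(e^{-f_z}\alpha)=e^{-f_z}\tau(z)\wedge\alpha.
$$
So multiplication by $e^{-f_z}$ is a chain map from $K$ to $(\Omega^\bdot(M_i),d+t_z)$. It is a quasi-isomorphism when $z=0$ by the K\"unneth formula, and for all other $z\in\B$ because both complexes are exact. Composing it with (\ref{eqn:projection}) and using (b) and (c), we obtain
$$
[E_i,\partial_i]=\chi(X_i)\beta.
$$

The second computation takes place in the limit. Set $\theta(z)=\sum_jz_j\theta_j$. For each $a\in A$, Theorem~\ref{thm:limit} implies that
$$
\|t_z\iota_ia-\iota_i(\theta(z)\wedge a)\|_2\to0
$$
uniformly on $\B$. Since $h$ is uniformly bounded and annihilates $E_i$, it follows that $\|ht_z\iota_ia\|_2\to0$, and therefore that $\|(1+ht_z)^{-1}\iota_ia-\iota_ia\|_2\to0$. Also $\|d\iota_ia\|_2\to0$. Thus $\iota_i^{-1}\partial_{i,z}\iota_i$ converges to $\theta(z)\wedge\,\cdot\,$, uniformly on $\B$. By (\ref{eqn:splitting}), the limit is the Koszul complex tensored with $B$. So (a) and (c) give
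$$
[E_i,\partial_i]=\chi(B)\beta
$$
for large $i$. The result follows, as $\beta$ has infinite order. \qed

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Suppose that the theorem fails in dimension $n$. Then there is a sequence $M_i\cong X_i\times T^k$ as in Section~\ref{sec:twisted} in which every $X_i$ violates the conclusion. We return to real coefficients and take $i$ large.

By Proposition~\ref{prop:euler}, $\chi(B)=2+b_2(X_i)>0$. If $B^1$ contained a nonzero vector $u$, then $B$ would be the tensor product of $\Lambda^\bdot(\R u)$ with a graded vector space, and $\chi(B)$ would vanish. So $B^1=0$. The Hodge star of $\Theta^\perp$ commutes with $H$, so $B^3=0$ as well. Consequently
$$
\dim B^2=b_2(X_i)\quad\text{and}\quad \dim E_i=2^k\dim B=b(M_i).
$$
The second equality shows that $E_i$ is exactly the space of harmonic forms.

Write $B^2=B^+\oplus B^-$, where $B^\pm$ is the space of $H$-invariant elements of the 3-dimensional space $\Lambda^\pm\Theta^\perp$ of self-dual or anti-self-dual 2-forms. The group $H$ acts on each of these through $\SO(3)$. A rotation of $\R^3$ that fixes a plane pointwise is the identity, so
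\begin{equation}
\label{eqn:013}
\dim B^\pm\in\{0,1,3\}.
\end{equation}

It remains to compare these dimensions with $b^\pm(X_i)$. Define a quadratic form on $A^2=\Lambda^2\Theta\oplus B^2$ by
$$
Q_i(a)=\frac1{\vol(M_i)}\int_{M_i}\iota_ia\wedge\iota_ia\wedge\theta_{i,1}\wedge\dots\wedge\theta_{i,k}.
$$
The map $\iota_i$ identifies $A^2$ with $H^2(M_i;\R)=H^2(T^k;\R)\oplus H^2(X_i;\R)$. Under this identification, $Q_i$ is the sum of the zero form on the first summand and a nonzero multiple of the intersection form on the second. So its indices of inertia are $b^+(X_i)$ and $b^-(X_i)$, in some order.

By (\ref{eqn:products}), $Q_i$ converges to the form
$$
Q(a)=\ast(a\wedge a\wedge\theta_1\wedge\dots\wedge\theta_k).
$$
For a suitable orientation of $\Theta^\perp$, this is positive definite on $B^+$ and negative definite on $B^-$. The same is then true of $Q_i$ for large $i$. Since $\dim B^++\dim B^-=b_2(X_i)$ is the rank of $Q_i$, the indices of inertia of $Q_i$ are $\dim B^+$ and $\dim B^-$. By (\ref{eqn:013}), $X_i$ satisfies the conclusion of the theorem. This is a contradiction. \qed

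\section{Manifolds with Large Betti Numbers}
\label{sec:large}

We return to an arbitrary sequence $M_i$ as in Section~\ref{sec:limit}. The hypotheses of Theorem~\ref{thm:gap} will force the limit group to be trivial, so we begin with that case.

\subsection{Lie algebra models}

A Lie algebra structure $\g$ on the dual of $V$ is the same thing as a derivation $\partial$ of $\Lambda^\bdot V$ of degree 1 with $\partial^2=0$. The cohomology of $(\Lambda^\bdot V,\partial)$ is then $H^\bdot(\g)$.

\begin{proposition}
\label{prop:model}
If $H$ is trivial, then for all large $i$ there are a real Lie algebra $\g_i$ of dimension $n$ and a quasi-isomorphism of differential graded algebras
$$
(\Lambda^\bdot\g_i^\ast,\partial)\to\Omega^\bdot(M_i).
$$
\end{proposition}

\begin{proof}
Let $v^1,\dots,v^n$ be the standard basis of $V$, and set $\xi^a=\iota_iv^a$. An $n$-tuple $\eta=(\eta^1,\dots,\eta^n)$ of continuous 1-forms on $M_i$ determines an algebra homomorphism $\phi_\eta$ from $\Lambda$ to the continuous forms, with $\phi_\eta(v^a)=\eta^a$. By (\ref{eqn:products}), the norm of $P\phi_\xi-\iota_i:\Lambda\to E_i$ tends to 0. The $\xi^a$ are uniformly bounded, so $\eta\mapsto\phi_\eta$ is Lipschitz for the sup norm on the unit ball about $\xi$, uniformly in $i$. There is therefore a $\rho\in(0,1)$, independent of $i$, such that for large $i$ the map $P\phi_\eta:\Lambda\to E_i$ has an inverse of norm at most 2 whenever $\|\eta-\xi\|_\infty\le\rho$.

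For such $\eta$, define $c^a(\eta)\in\Lambda^2V$ by
\begin{equation}
\label{eqn:c}
P\phi_\eta\big(c^a(\eta)\big)=d\xi^a.
\end{equation}
Since $\|d\xi^a\|_2\le\delta_i$, both the norm and the Lipschitz constant of $\eta\mapsto c^a(\eta)$ are at most $C\delta_i$. By Lemma~\ref{lem:h}, $h$ extends to an operator on continuous forms whose norm is bounded independently of $i$. So for large $i$ the right hand side of the equation
\begin{equation}
\label{eqn:fixed}
\eta^a=\xi^a+h\,\phi_\eta\big(c^a(\eta)\big),\qquad a=1,\dots,n,
\end{equation}
is a contraction of the ball $\|\eta-\xi\|_\infty\le\rho$ into itself. Let $\eta$ be its fixed point, and write $\phi=\phi_\eta$ and $c^a=c^a(\eta)$. By elliptic regularity, $h$ maps $C^0$ into $C^{0,1/2}$ and $C^{m,1/2}$ into $C^{m+1,1/2}$. So $\eta$ is smooth.

Let $\partial$ be the derivation of $\Lambda$ of degree 1 with $\partial v^a=c^a$, and set
$$
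F^a=d\eta^a-\phi(c^a),\qquad \|F\|=\max_a\|F^a\|_2.
$$
We will show that $F^a=0$ and $\partial c^a=0$. Equations (\ref{eqn:fixed}), (\ref{eqn:c}) and (\ref{eqn:contraction}) give
\begin{equation}
\label{eqn:F}
F^a=(P+dh-1)\phi(c^a)=-h\,d\phi(c^a).
\end{equation}
Substituting $d\eta^b=\phi(c^b)+F^b$ into the Leibniz rule gives
\begin{equation}
\label{eqn:bianchi}
d\phi(c^a)=\phi(\partial c^a)+G^a,
\end{equation}
where $G^a$ is a linear combination of the forms $F^b\wedge\eta^{b'}$ whose coefficients are, up to sign, coefficients of $c^a$. In particular, $\|G^a\|_2\le C\delta_i\|F\|$.

By (\ref{eqn:c}), $P\,d\phi(c^a)=dP\phi(c^a)=dd\xi^a=0$. Applying $P$ to (\ref{eqn:bianchi}) thus gives $P\phi(\partial c^a)=-PG^a$, so that
\begin{equation}
\label{eqn:jacobi}
|\partial c^a|\le C\delta_i\|F\|.
\end{equation}
Now (\ref{eqn:F}), (\ref{eqn:bianchi}) and Lemma~\ref{lem:h} imply that $\|F\|\le C\delta_i\|F\|$. For large $i$ this forces $F=0$, and then $\partial c^a=0$ by (\ref{eqn:jacobi}).

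It follows that $\partial^2=0$ and that $\phi:(\Lambda,\partial)\to\Omega^\bdot(M_i)$ is a homomorphism of differential graded algebras. Since $P\phi$ is an isomorphism of complexes and $P$ is a quasi-isomorphism, $\phi$ is a quasi-isomorphism.
\end{proof}

\begin{lemma}
\label{lem:lie}
Let $\g$ be a real Lie algebra of dimension $n\ge3$.
\begin{enumerate}
\item If $\dim H^\bdot(\g)>2^{n-1}$, then $\g$ is nilpotent.
\item If $\dim H^\bdot(\g)>3\cdot2^{n-2}$, then $\g$ is abelian.
\item If $\dim H^p(\g)=\binom np$ for some $0<p<n$, then $\g$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $x\in\g$ acts on the complex $\Lambda^\bdot\g^\ast$ and acts trivially on its cohomology. So $\dim H^\bdot(\g)$ is at most the dimension of the generalized kernel of $x$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $x$ on $\g^\ast$, this dimension is the number of subsets $S$ of $\{1,\dots,n\}$ with $\sum_{j\in S}\lambda_j=0$. If $\lambda_1\ne0$ and $1\notin S$, then at most one of $S$ and $S\cup\{1\}$ is such a subset, so there are at most $2^{n-1}$ of them. Engel's theorem now gives (1).

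For (2), we know that $\g$ is nilpotent. Suppose that $[x,y]=w\ne0$. Nilpotence implies that $x$, $y$ and $w$ are linearly independent. Extend them to a basis, multiply $x$ and $y$ by $s$, and multiply all other basis vectors by $s^2$. As $s\to0$, the structure constants converge to those of the sum of the 3-dimensional Heisenberg algebra and $\R^{n-3}$. This algebra has cohomology of dimension $6\cdot2^{n-3}$. By semicontinuity, $\dim H^\bdot(\g)\le3\cdot2^{n-2}$, a contradiction.

In case (3), $\partial$ vanishes in degrees $p-1$ and $p$. So for all $v\in\g^\ast$ and $\alpha\in\Lambda^{p-1}\g^\ast$ we have $\partial v\wedge\alpha=\partial(v\wedge\alpha)=0$. Since $p+1\le n$, this implies that $\partial v=0$.
\end{proof}

\subsection{From the model to the manifold}

We use the following form of the Margulis lemma.

\begin{theorem}[Kapovitch--Wilking \cite{kapovitch-wilking}]
\label{thm:kw}
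For each $n$ there is an $\e>0$ such that, if $M$ is a closed connected Riemannian $n$-manifold with $\diam(M)^2\Ric\ge-\e$, then $\pi_1(M)$ has a nilpotent subgroup of finite index and of Hirsch length at most $n$. If the Hirsch length is $n$, then $M$ is homeomorphic to an infranilmanifold.
\end{theorem}

\begin{corollary}
\label{cor:nil}
Suppose that $H$ is trivial and that $i$ is large. If $\g_i$ is nilpotent, then $M_i$ is homeomorphic to a nilmanifold. If $\g_i$ is abelian, then $M_i$ is homeomorphic to $T^n$.
\end{corollary}

\begin{proof}
When $\g_i$ is nilpotent, $\Lambda^\bdot\g_i^\ast$ is the real minimal model of $M_i$. By Sullivan's theory \cite{sullivan}, $\g_i$ is the Lie algebra of the real unipotent completion of $\pi_1(M_i)$. So $\pi_1(M_i)$ surjects onto a nilpotent group of Hirsch length $n$. By Theorem~\ref{thm:kw}, the kernel is finite and $M_i$ is homeomorphic to an infranilmanifold. Its fundamental group is torsion free, so the kernel is trivial and $\pi_1(M_i)$ is nilpotent. An infranilmanifold with nilpotent fundamental group is a nilmanifold \cite{auslander}. If $\g_i$ is abelian, then $\pi_1(M_i)\cong\Z^n$, and the nilmanifold is a torus.
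\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

Suppose that one of the three assertions fails for a sequence $M_i$ satisfying (\ref{eqn:standing}) with $\e_i\to0$.

We first show that in cases (1) and (2) we may take the $M_i$ to be orientable. If $M_i$ is not orientable, then Poincar\'e duality on its orientation cover exchanges the invariant and anti-invariant cohomology. So $b(M_i)$ is half the total Betti number of the cover. The covers have diameter at most 4, so Theorem~\ref{thm:limit} bounds their total Betti numbers by $2^n$ for large $i$. This gives $b(M_i)\le2^{n-1}$, contrary to hypothesis.

Now let $H$ be a limit group. We claim that it is trivial. In cases (1) and (2), $\dim\Lambda^H\ge b(M_i)>2^{n-1}$. Suppose that $g\in H$ is not the identity. Choose a basis $u_1,\dots,u_n$ of $V\otimes\C$ consisting of eigenvectors of $g$, with $gu_1\ne u_1$. For each monomial $m$ in $u_2,\dots,u_n$, at most one of $m$ and $u_1\wedge m$ is fixed by $g$. So $\dim\Lambda^H\le2^{n-1}$, a contradiction.

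In case (3), $H$ acts trivially on $\Lambda^pV$. It therefore preserves every $p$-dimensional subspace of $V$, and hence every line. So $H\subseteq\{\pm1\}$. But $-1$ lies in $\SO(n)$ and acts trivially on $\Lambda^pV$ only when $n$ and $p$ are both even. This proves the claim.

By Proposition~\ref{prop:model}, $H^\bdot(M_i;\R)\cong H^\bdot(\g_i)$ for large $i$. By Lemma~\ref{lem:lie}, $\g_i$ is nilpotent in case (1) and abelian in cases (2) and (3). Corollary~\ref{cor:nil} now shows that $M_i$ satisfies the assertion that it was chosen to violate. \qed

\section{Open Problems}
\label{sec:problems}

The torus factor in Theorem~\ref{thm:main} is what allows us to twist the de~Rham complex. I do not know how to control the cancellation in $E_i$ when it is replaced by a sphere.

\begin{question}
Does $(\CP^2\#\CP^2)\times S^m$ have almost nonnegative curvature operator for some $m\ge2$?
\end{question}

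The value 3 in Theorem~\ref{thm:main} and the parity condition in Theorem~\ref{thm:gap} have a common source. When $n$ is even, the flat orbifold $T^n/\{\pm1\}$ has $b_p=\binom np$ for all even $p$, and when $n=4$ it has $b^+=b^-=3$. The construction of the limit group does not distinguish manifolds from orbifolds.

\begin{question}
Does part (3) of Theorem~\ref{thm:gap} hold when $n$ and $p$ are both even? Can the value 3 be removed from Theorem~\ref{thm:main}?
\end{question}

Herrmann, Sebastian and Tuschmann also asked whether manifolds with almost nonnegative curvature operator are rationally elliptic \cite[Question~4.5]{hst}. Theorem~\ref{thm:limit} does not settle this, as it places no restriction on $H$.

\begin{problem}
Determine which closed subgroups of $\SO(n)$ are limit groups of sequences of simply connected manifolds.
\end{problem}

\end{document}
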